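\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\M}{\mathcal M}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\cP}{\mathcal P}
\newcommand{\Pb}{\overline{\mathcal P}}
\newcommand{\Tb}{\overline T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cB}{\mathcal B}
\newcommand{\Dh}{D_{\rm hor}}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title[Slope inequalities for pointed curves]{Slope inequalities for pointed curves and the boundary of strata of differentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The linear inequalities between the invariants of a semistable fibration with a section form a cone of divisor classes on $\Mb_{g,1}$. We determine this cone for all sufficiently large $g$. It is spanned by Moriwaki's inequality, the Hodge index inequality and the boundary classes. The proof rests on a closed formula for three Hodge integrals on the boundary of the minimal stratum of abelian differentials. It also shows that no stratum of meromorphic differentials of large genus is affine, contrary to a statement in the literature.
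\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A divisor class on the moduli space $\Mb_{g,n}$ of complex stable curves is {\em nef over} $\M_{g,n}$ if it has non-negative degree on every complete irreducible curve that meets $\M_{g,n}$. Such a class is the same thing as a linear inequality between the invariants of semistable fibrations with $n$ sections. For $n=0$ the basic example is the slope inequality of Cornalba--Harris \cite{CH} and Xiao \cite{X}. The whole cone was found in this case by Moriwaki \cite{M1}: it is spanned by one sharper inequality and the boundary classes.

For $n=1$ there is a second classical inequality. The Hodge index theorem gives $\omega^2\le 4g(g-1)\,\omega\cdot S$ for every section $S$, cf. \cite{Sz}. Its refinement by boundary terms was introduced by Moriwaki \cite{M2}, and both inequalities were interpreted through normal functions by Hain \cite{H}. To our knowledge it has remained undecided whether any further inequality exists. The obstacle is that one of the expected extremal families is missing, namely a non-isotrivial complete family of smooth curves on which $(2g-2)S-\omega$ is fibrewise torsion. This would be a complete curve in a stratum of differentials, and none is known \cite[Section 6.2]{CY}. Mullane \cite{Mu} has recently shown that the minimal strata of abelian differentials contain none for $g\le 6$.

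We prove that in large genus there is no further inequality. In particular, the constant $4g(g-1)$ cannot be lowered even if one adds an arbitrary multiple of the number of nodes to the right-hand side. We do not construct the missing family. Instead we show that on one component of the minimal stratum no divisor supported on the boundary is big, which has the same numerical effect. The argument uses test curves. Two kinds are standard: pencils of elliptic tails, and Teichm\"uller curves as in \cite{CM}. The third is a numerical class cut out by $\lambda_{g-1}\lambda_{g-2}$, whose vanishing on the boundary of $\Mb_{g-1}$ we borrow from Faber \cite{F}. We do not compute the genus from which the result holds.

The same statement about the minimal stratum implies that no non-empty stratum of meromorphic differentials of large genus is affine. This contradicts \cite[Theorem 1.2]{Ch2}, and we comment on the discrepancy at the end.

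Section 2 describes the horizontal boundary of the minimal stratum and evaluates the Hodge integrals on it (Theorem 1). In Section 3 we deduce that the boundary is not big (Theorem 2), determine the cone (Theorem 3), and treat the meromorphic strata (Theorem 4).

\section{Hodge integrals on the horizontal boundary}

\subsection{Strata of differentials}

All divisors and cycles have rational coefficients. For $g\ge3$ the classes $\lambda,\psi,\delta_0,\delta_1,\dots,\delta_{g-1}$ form a basis of ${\rm Pic}(\Mb_{g,1})\otimes\Q$. Here $\delta_0$ counts non-separating nodes, and $\delta_j$ counts separating nodes whose {\em unmarked} side has genus $j$.

For integers $m=(m_1,\dots,m_n)$ with sum $2g-2$, let $\cP(m)\subset\M_{g,n}$ be defined by the equation $\omega_C\cong\mathcal O(\sum m_ix_i)$ in the universal Picard variety. With this scheme structure $\cP(m)$ is smooth. Its dimension is $2g-2+n$ if all $m_i\ge0$, and $2g-3+n$ otherwise \cite{Sch}.

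We compactify $\cP(m)$ by the space $\Pb(m)$ of projectivized multi-scale differentials \cite{BCGGM}. This is a smooth orbifold with normal crossing boundary, mapping to $\Mb_{g,n}$, and its coarse space is projective \cite{CCM}. A boundary point is a stable curve whose components are arranged in levels and carry non-zero differentials, with order $m_i$ at $x_i$ and no other zeros or poles away from the nodes. A node is {\em horizontal} if its branches lie on the same level; then both have simple poles, with opposite residues. At any other node the orders are $k-1$ on the upper branch and $-k-1$ on the lower one, with $k\ge1$. We use the following facts from \cite{BCGGM,CMZ1}.
\begin{itemize}
\item A point with $l+1$ levels lies on $l$ {\em vertical} branches of the boundary, and on one {\em horizontal} branch for each horizontal node.
\item If a top component without marked poles is attached by a single node, the residue on the lower branch of this node is zero. For a curve with two levels and one node there is no other residue condition.
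\item Up to finite covers, a vertical divisor is the product of the compactified strata of its two levels, with the residue conditions imposed.
\end{itemize}

\subsection{The horizontal divisor}

From now on $g\ge5$, and we put
$$h=g-1,\qquad N=2h-1.$$
Let $T$ be a connected component of the minimal stratum $\cP(2g-2)$, and let $\Tb$ be its closure in $\Pb(2g-2)$.

\begin{lemma}\label{irr}
The horizontal boundary of $\Tb$ is irreducible.
\end{lemma}

\begin{proof}
Normalizing the node identifies the components of the horizontal boundary of $\Pb(2g-2)$ with the components of the stratum $(2h,-1,-1)$ in genus $h$, with unordered poles. There are three of these \cite{Bo}. The stratum $\cP(2g-2)$ also has three components \cite{KoZ}. Their closures are disjoint, and each has horizontal boundary points, for instance the cusps of its Teichm\"uller curves.
\end{proof}

Let $\Dh$ be the part of $\delta_0|_{\Tb}$ supported on the horizontal boundary. We say that a vertical prime divisor has {\em type} $j$ if its general curve has just one node and its upper component has genus $j$. This component is the unmarked one. Together with the node it lies in a connected component $P_D$ of $\cP(2j-2)$. We normalize a divisor $D$ of type $j$ to be the part of $\delta_j|_{\Tb}$ supported on it. Let $\delta_h^{\rm hyp}$ be the sum of the divisors of type $h$ for which $P_D$ is the hyperelliptic component.

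Let $\widetilde D$ be the normalization of the horizontal boundary, with an ordering $p,q$ of the branches of the distinguished node. Denote the marked point by $x$. Then $\widetilde D$ maps birationally onto a union of components of the closure $V\subset\Mb_{h,3}$ of $\cP(2h,-1,-1)$, and each component of $V$ arises from exactly one $T$. For a divisor class $E$ put
$$\br{E}_T=\int_{\widetilde D}\lambda_h\lambda_{h-1}\,E,\qquad \br{E}=\sum_T\br{E}_T,$$
where $\lambda_h,\lambda_{h-1}$ are pulled back from $\Mb_h$. Note that $\dim\widetilde D=2h$.

\begin{lemma}\label{pair}
{\rm(i)} If $Z$ is effective and does not contain $\Dh$, then $\br{Z}_T\ge0$.

{\rm(ii)} If $D$ is a vertical prime divisor not of type $1$ or $h$, then $\br{D}_T=0$.
\end{lemma}

\begin{proof}
The Hodge bundle on $\Mb_h$ is nef. Products of Chern classes of a nef bundle have non-negative degree on effective cycles \cite{FL}, which gives (i).

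The class $\lambda_h\lambda_{h-1}$ vanishes on the boundary of $\Mb_h$ \cite{F}. So it suffices to list the boundary divisors of $\widetilde D$ whose general point maps to $\M_h$. At such a point, after the distinguished node is normalized, the curve is a smooth curve of genus $h$ with rational trees attached.

Suppose that the second branch of the boundary through this point is horizontal. Then there is a single rational tail, with a simple pole at its node, containing at least two of $x,p,q$. The orders on it cannot add up to $-2$, so this does not occur.

Thus there are two levels and one horizontal node. A lower component not containing $x$ would have poles at all its nodes and no zeros, which contradicts stability. Hence the lower level is irreducible. The upper components have no poles other than $p$ and $q$. By the residue theorem, $p$ and $q$ therefore lie on the same component, whichever level they are on. The dual graph is a star centred at the lower component, and stability leaves three cases:
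\begin{itemize}
\item[(a)] the lower component has genus $h$, and the upper one is rational and contains $p,q$;
\item[(b)] the upper component has genus $h$, and the lower one is rational and contains $x,p,q$;
\item[(c)] there are two upper components, one of genus $h$ and one rational containing $p,q$, and the lower one is rational.
\end{itemize}
In case (c) the lower differential is $u^{2h}du/(u-1)^2$. Its residue at $u=1$ is non-zero, so this case is excluded. Cases (a) and (b) lie on divisors of types $1$ and $h$ respectively.
\end{proof}

In particular $\br{\Dh}_T=\br{\delta_0}_T$, and for $j=1,h$ the number $\br{\delta_j}_T$ is the sum of $\br{D}_T$ over the divisors of type $j$. Let $B_{2h}$ be the Bernoulli number, and put
\begin{equation}\label{Mn}
\nu=\frac{|B_{2h}|}{2h},\qquad M_n=\int_0^1\frac{y(y+1)\cdots(y+n-1)}{n!}\,dy,\qquad M_0=1 .
\end{equation}

\begin{theorem}\label{ints}
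We have
$$\br{\delta_0}=-2(N+1)\,\nu,\qquad \br{\delta_1}=\nu\sum_{n=0}^NM_n,\qquad \br{\delta_h}=\nu M_N,$$
and $\br{\delta_h^{\rm hyp}}\le 4^hN\nu/(2h+1)!$.
\end{theorem}

\subsection{Evaluation of the integrals}

Let $\cC^n$ be the $n$-th fibre power of the universal curve over $\M_h$, with cotangent classes $K_i$ and diagonals $\Delta_{ij}$. For a Chow class $\alpha$ on $\cC^n$, define $\varepsilon(\alpha)$ as follows: push $\alpha$ forward to $\M_h$, extend the part of degree $h-2$ to $\Mb_h$, and integrate against $\lambda_h\lambda_{h-1}$. The result does not depend on the extension.

For a power series $\varphi=\sum\varphi_jt^j$ write
$$\kappa(\varphi)=\sum_j\varphi_j\kappa_j,\qquad \cB\varphi=\sum_j\frac{\varphi_j\,z^{2j}}{(2j+1)!!}.$$
Put $\gamma=\nu/\bigl(2^NN(N-1)\bigr)$ and $(a)_r=a(a+1)\cdots(a+r-1)$.

\begin{lemma}\label{gen}
We have $\varepsilon(e^{\kappa(\varphi)})=\gamma\,[z^{N-3}]\,(\cB e^{-\varphi})^{1-N}$.
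\end{lemma}

\begin{proof}
Faber's intersection number formula \cite{F}, for whose proof see \cite{LX,BS}, can be written as
$$\int_{\Mb_{h,n}}\lambda_h\lambda_{h-1}\prod_{i=1}^n\psi_i^{j_i+1}=\frac{\gamma\,(N-1)_n}{\prod_i(2j_i+1)!!},\qquad j_i\ge0,\quad\sum_i j_i=h-2 .$$
If $\varphi_0=0$, then $e^{\kappa(\varphi)}$ is the sum over $n\ge0$ of the push-forwards from $\Mb_{h,n}$ of $\frac1{n!}\prod_i\psi_i(1-e^{-\varphi(\psi_i)})$, see \cite{KMZ}. The binomial series now gives the claim. A constant term $\varphi_0$ multiplies both sides by $e^{(N-1)\varphi_0}$, since $\kappa_0=N-1$.
\end{proof}

For integers $a_i$ with sum $2h-2$ put
$$\theta(a)=-\frac{\kappa_1}2+\sum_i\frac{a_i(a_i+2)}2K_i-\sum_{i<j}a_ia_j\Delta_{ij}.$$
The line bundle $\omega(-\sum a_ix_i)$ defines a map from $\cC^n$ to the universal Jacobian, and the pullback of the class of the zero section is $\theta(a)^h/h!$, see \cite{H,GZ}.

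Below, $\CT$ is the constant term of a Laurent series at $z=0$, and
$$s_b=\sinh bz,\quad c_b=\cosh bz,\quad s=s_1,\quad c=c_1,\quad R_b=bz\,s_b-c_b .$$

\begin{lemma}\label{ct}
For $a+b=N-1$ we have
\begin{equation}\label{two}
\varepsilon\bigl(e^{\theta(a,b)}\bigr)=-2^{-N}\nu\,\CT\frac{s_as_b}{s^{N+1}} .
\end{equation}
For the weights $(a_x,a_p,a_q)=(N+1,-1,-1)$ we have
\begin{equation}\label{three}
\varepsilon\bigl(K_p\,e^{\theta}\bigr)=(N+1)\,\nu-2^{-N}\nu\,\CT\frac{s_2s_{N+1}}{s^{N+1}} .
\end{equation}
\end{lemma}

\begin{proof}
For a set $I$ of points let $a_I=\sum_{i\in I}a_i$ and $f_I(t)=e^{a_I(a_I+2)t/2}$. Since $\Delta_{ij}^2=-K_i\Delta_{ij}$, the class $e^{\theta+\kappa_1/2}$ is a sum over the partitions of the set of points. In each term, a block $I$ contributes its diagonal times $F_I(K)$, where
\begin{gather*}
F_i=f_i,\qquad F_{ij}=(f_if_j-f_{ij})/t,\\
F_{ijk}=(f_{ijk}-f_{ij}f_k-f_{ik}f_j-f_{jk}f_i+2f_if_jf_k)/t^2 .
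\end{gather*}
The push-forward of a block is $\kappa(G_I)$ with $G_I=(F_I-F_I(0))/t$. In the presence of the factor $K_p$, we have $G_I=F_I$ instead for the block containing $p$.

Apply Lemma \ref{gen} to $\varphi=-t/2+\sum\epsilon_IG_I$ and take the multilinear terms in the $\epsilon_I$. Since $\cB e^{t/2}=s/z$, either integral equals
\begin{equation}\label{sum}
\gamma\,\CT\sum_{\Pi}(-1)^{|\Pi|}(N-1)_{|\Pi|}\,\frac{z^{|\Pi|+2}}{s^{N-1+|\Pi|}}\prod_{I\in\Pi}U_I,\qquad U_I=\cB(e^{t/2}u_I).
\end{equation}
Here $\Pi$ runs over the partitions of the set of points, and $u_I$ is the sum of $\prod_J(-G_J)$ over the partitions of $I$ into blocks $J$. For blocks without the factor $K_p$ this gives
$$u_i=\frac{1-f_i}t,\qquad u_{ij}=\frac{f_{ij}-f_i-f_j+1-a_ia_jt}{t^2},$$
and for blocks with it
$$u_p=-f_p,\quad u_{pi}=\frac{f_{pi}-f_p}t,\quad u_{pij}=-\frac{f_{pij}-f_{pi}-f_{pj}+f_p-a_ia_jtf_p}{t^2}.$$

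We have $e^{t/2}f_I=e^{(a_I+1)^2t/2}$. To evaluate $U_I$ term by term, extend $\cB$ by $t^{-1}\mapsto z^{-2}$ and $t^{-2}\mapsto-z^{-4}$. Then
$$\cB(e^{b^2t/2}/t)=c_b/z^2,\qquad \cB(e^{b^2t/2}/t^2)=R_b/z^4 .$$
Also $\CT(zF)=\Res F$ and $\CT(F/z)=\CT F'$. The latter rule yields
\begin{equation}\label{parts}
\CT\frac{R_b}{z\,s^N}=N\CT\frac{c\,c_b}{s^{N+1}} .
\end{equation}

For two points, $z^2U_1=c-c_{a+1}$, $z^2U_2=c-c_{b+1}$, and
$$z^4U_{12}=R_N-R_{a+1}-R_{b+1}+R_1-ab\,z^2c .$$
Use \eqref{parts} and $\Res c/s^N=0$. Then \eqref{sum} becomes $2^{-N}\nu\CT(c_{a+1}c_{b+1}-c\,c_N)/s^{N+1}$, and the numerator equals $-s_as_b$. This is \eqref{two}.

For three points,
\begin{gather*}
U_p=-1,\qquad z^2U_q=z^2U_{pq}=c-1,\\
z^2U_x=c-c_{N+2},\qquad z^2U_{px}=c_{N+1}-1,\\
z^4U_{qx}=R_{N+1}-R_{N+2}-R_0+R_1+(N+1)z^2c,\\
z^4U_{pqx}=-R_N+R_1+R_{N+1}-R_0-(N+1)z^2 .
\end{gather*}
By \eqref{parts}, the sum \eqref{sum} is $2^{-N}\nu$ times the constant term of
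\begin{multline*}
\frac{c\,(c_N-c-c_{N+1}+1)}{s^{N+1}}+\frac{(N+1)z}{Ns^N}-\frac{(N+1)z(c-1)(c_{N+2}-c)}{s^{N+2}}\\
+\frac{R_{N+2}-R_{N+1}+R_0-R_1-(N+1)z^2c}{s^{N+1}}
+\frac{(c-1)(c_{N+1}-c_{N+2}+c-1)}{s^{N+1}} .
\end{multline*}
The terms with no explicit factor $z$ add up to $c\,(c_N-c_{N+2})/s^{N+1}=-s_2s_{N+1}/s^{N+1}$. The others add up to $z$ times
$$\left(\frac{(N+1)z}{Ns^N}+\frac{c_{N+2}-c-c_{N+1}+1}{s^{N+1}}\right)'+(N+1)\frac{s_{N+1}}{s^{N+1}} .$$
The derivative has no residue. Put $v=1-e^{-2z}$, so that $e^z/s=2/v$ and $dz=dv/(2(1-v))$. Then $\Res\,(e^z/s)^{N+1}=2^N$. As $N$ is odd, $s_{N+1}/s^{N+1}$ is the odd part of $(e^z/s)^{N+1}$, so it has the same residue. This proves \eqref{three}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ints}]
Consider the scheme $\{2hx\sim K+p+q\}$ in $\cC^3$. Each of its components has dimension at least $2h$. By the residue theorem, $x=p$ on it if and only if $x=q$. Its part on the diagonals therefore consists of $\cP(2h,-2)$ and $\cP(2h-2)$, both of dimension $2h-1$. So the scheme is a generically reduced local complete intersection supported on the image of $V$, and this image has class $\theta^h/h!$.

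Let $D_I\subset\Mb_{h,3}$ be the divisor where the points of $I$ lie on a rational tail. Over $\M_h$, the gluing map to $\Mb_{g,1}$ gives
$$\delta_0=-\psi_p-\psi_q+D_{xp}+D_{xq},\qquad\delta_1=D_{pq},\qquad\delta_h=D_{xpq},$$
and the contraction to $\cC^3$ gives
$$\Delta_{pq}=D_{pq}+D_{xpq},\qquad\Delta_{xp}=D_{xp}+D_{xpq},\qquad K_p+\Delta_{pq}=\psi_p-D_{xp}.$$
By the list in the proof of Lemma \ref{pair}, $\br{D_{xp}}=\br{D_{xq}}=0$. Hence
$$\br{\delta_0}=-2\br{K_p+\Delta_{pq}},\qquad\br{\delta_1}=\br{\Delta_{pq}}-\br{\Delta_{xp}},\qquad\br{\delta_h}=\br{\Delta_{xp}} .$$
Restriction to a diagonal adds the corresponding weights. Thus $\br{\Delta_{xp}}$ and $\br{\Delta_{pq}}$ are given by \eqref{two} with $(a,b)=(N,-1)$ and $(N+1,-2)$, while $\br{K_p}$ is given by \eqref{three}. The formula for $\br{\delta_0}$ follows at once.

Next, the change of variable from $z$ to $v$ gives
$$\CT v^{-n}=[v^n]\frac{-v}{(1-v)\log(1-v)}=[v^n]\int_0^1(1-v)^{-y}dy=M_n .$$
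The functions $s_N/s^N$ and $s_2s_{N+1}/s^{N+1}$ are the even parts of $(2/v)^N$ and of $(1+e^{2z})(2/v)^N$. Since $e^{2z}=\sum_{k\ge0}v^k$, we get
$$\br{\Delta_{xp}}=\nu M_N,\qquad\br{\Delta_{pq}}=\nu M_N+\nu\sum_{n=0}^NM_n .$$
This proves the formulas for $\br{\delta_1}$ and $\br{\delta_h}$.

Finally, over $\M_h$ the divisor $\delta_h$ on $V$ pushes forward to the cycle of the scheme $Y=\{Nx\sim K+q\}\subset\cC^2$, which is supported on $\cP(2h-2)$. Let $u$ be a local fibre coordinate centred at $x$. Locally over $Y$ there is a section of $\omega(q)$ that equals a unit times $u^Ndu/(u-u(q))$ near $x$. Its residue must vanish, so $u(q)^N=0$ on $Y$. The subscheme $u(q)=0$ of $Y$ is the reduced stratum $\cP(2h-2)$. Therefore all multiplicities of $Y$ are at most $N$.

The hyperelliptic component of $\cP(2h-2)$ has degree $2h+2$ over the hyperelliptic locus in $\M_h$. The integral of $\lambda_h\lambda_{h-1}$ over the closure of that locus is $(4^h-1)\nu/(2h+2)!$, see \cite{FP}. This gives the bound for $\br{\delta_h^{\rm hyp}}$.
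\end{proof}

\begin{remark}
The computation on $\cC^3$ is valid for all $h\ge2$ and can be checked in low genus. For $h=2$, in units of $\int_{\Mb_2}\lambda_1\lambda_2$, it gives $\br{\Delta_{xp}}=18$, $\br{\Delta_{pq}}=128$ and $\br{K_p}=2\cdot32$. This agrees with the degree $2a^2b^2$ of the map $(x,y)\mapsto ax+by$ on a curve of genus 2. For $h=3$ it gives $\br{\Delta_{xp}}=5\,(308+8\cdot9)\int_{\Mb_3}\lambda_1\lambda_2\lambda_3$, in which one recognizes the hyperflex class $308\lambda$ and the hyperelliptic class $9\lambda$.
\end{remark}

\section{Divisors nef over the moduli space of pointed curves}

\subsection{The boundary of the minimal stratum}

We first collect what we need from Teichm\"uller dynamics.

\begin{lemma}\label{teich}
Let $P$ be a connected component of $\cP(2j-2)$, $j\ge1$. There are complete curves $C_n\subset\overline P$ and a number $\sigma(P)\in[0,12j]$ with the following properties.

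{\rm(i)} The $C_n$ miss the vertical boundary, and a proper closed subvariety of $\overline P$ contains $C_n$ for only finitely many $n$.

{\rm(ii)} We have $\psi\cdot C_n>0$ and $(\delta_0\cdot C_n)/(\psi\cdot C_n)\to(2j-1)\,\sigma(P)$.

{\rm(iii)} For $j=1$ we have $\sigma(P)=12$. For non-hyperelliptic $P$ we have $\sigma(P)\le\sigma_0$, where $\sigma_0$ is an absolute constant.
\end{lemma}

\begin{proof}
For $j=1$ take $C_n=\Mb_{1,1}$. Let $j\ge2$. Teichm\"uller curves are dense in $P$, and there are only countably many affine invariant submanifolds \cite{EMM}. Choose Teichm\"uller curves that eventually leave each proper one. They equidistribute in $P$ by \cite{EMM}, and we let $C_n$ be their closures. All nodes at their cusps are horizontal, so (i) holds.

On $C_n$ the tautological line bundle has class $(2j-1)\psi$ and positive degree, and
$$\frac{\delta_0\cdot C_n}{(2j-1)\,\psi\cdot C_n}=4\pi^2c_{\rm area}(C_n)=12L(C_n)-\frac{4j(j-1)}{2j-1},$$
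see \cite{EKZ,CM}. Here $c_{\rm area}$ is the area Siegel--Veech constant, and $L\le j$ is the sum of the Lyapunov exponents. By \cite{D}, $c_{\rm area}(C_n)\to c_{\rm area}(P)$. So (ii) holds with $\sigma(P)=4\pi^2c_{\rm area}(P)$.

The constant $c_{\rm area}$ of the whole minimal stratum is the volume-weighted mean over its components, and it tends to $1/2$ as $j\to\infty$ \cite{Sa}.\footnote{The regularity assumption made in \cite{Sa} was removed in \cite{CMSZ,CMZ2}.} The volumes of the two spin components are asymptotically equal \cite{CMSZ}, and the hyperelliptic volume is negligible \cite{AEZ}. This proves (iii).
\end{proof}

\begin{lemma}\label{pole}
Let $E$ be a divisor supported on the boundary of $\Tb$ and linearly equivalent to an effective divisor $Z$ with no boundary component. Let $e$ be the coefficient of $\Dh$ in $E$, and let $e_D$ be the coefficient of a divisor $D$ of type $j$. Then
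$$e_D\le(2j-1)\,\sigma(P_D)\,e .$$
\end{lemma}

\begin{proof}
Fix a general lower component, and let the upper one move along $C_n\subset\overline{P}_D$. After a finite base change this gives a complete curve $C\subset D$, which is not contained in $Z$ for large $n$. All points of $C$ have exactly two levels, so $C$ meets no boundary divisor other than $D$ and $\Dh$. Up to the degree of the base change,
$$\Dh\cdot C=\delta_0\cdot C_n,\qquad D\cdot C=\delta_j\cdot C=-\psi\cdot C_n .$$
Now $E\cdot C\ge0$ reads $e_D\,(\psi\cdot C_n)\le e\,(\delta_0\cdot C_n)$. Let $n\to\infty$.
\end{proof}

\begin{theorem}\label{notbig}
There is $g_0$ such that for every $g\ge g_0$ the stratum $\cP(2g-2)$ has a component $T$ for which no divisor supported on $\Tb\setminus T$ is big.
\end{theorem}

\begin{proof}
For each component $T$ put
$$\Lambda_T=\br{\delta_0}_T+12\br{\delta_1}_T+\sigma_0N\br{\delta_h}_T+12hN\br{\delta_h^{\rm hyp}}_T .$$
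By Theorem \ref{ints},
$$\frac1\nu\sum_T\Lambda_T\le-2(N+1)+12\sum_{n=0}^NM_n+\sigma_0NM_N+\frac{12hN^24^h}{(2h+1)!}.$$
For $n\ge1$ the integrand in \eqref{Mn} is $\prod_{i=1}^n\bigl(1-\frac{1-y}i\bigr)\le e^{-(1-y)H_n}$, where $H_n=\sum_{i\le n}1/i$. Hence $0<M_n\le1/H_n\to0$, and the right-hand side above is $-2N+o(N)$. For large $g$ we can therefore choose $T$ with $\Lambda_T<0$.

Suppose that a boundary divisor on $\Tb$ is big. By Kodaira's lemma it is equivalent to $A+G$, with $A$ ample and $G$ effective. Move the boundary components of $G$ to the other side, and choose $A$ effective and general. We obtain a boundary divisor $E\sim A+G'$, where $A+G'$ is effective and has no boundary component.

By Lemma \ref{irr}, the horizontal part of $E$ is $e\Dh$ for a single number $e$. On a curve $C_n\subset\Tb$ from Lemma \ref{teich} that is not contained in $G'$, we have $e\,(\delta_0\cdot C_n)=E\cdot C_n>0$. So $e>0$. Lemmas \ref{pair}, \ref{teich} and \ref{pole} now give
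$$0\le\br{E}_T=e\br{\delta_0}_T+\sum_{D\text{ of type }1\text{ or }h}e_D\br{D}_T\le e\Lambda_T<0,$$
a contradiction.
\end{proof}

\begin{corollary}\label{neg}
Let $T$ be as in Theorem \ref{notbig}, and let $E$ be supported on $\Tb\setminus T$. If $\alpha\lambda+E$ is pseudo-effective, then $\alpha\ge0$.
\end{corollary}

\begin{proof}
The marked point is a Weierstrass point, so the period map of $T$ has finite fibres and $\lambda$ is big on $\Tb$. If $\alpha<0$, then $E$ would be big.
\end{proof}

\subsection{The cone of slope inequalities}

Following Moriwaki \cite{M2}, consider the classes
\begin{align*}
\mu&=(8g+4)\lambda-g\delta_0-\sum_{j=1}^{g-1}4j(g-j)\,\delta_j,\\
\vartheta&=4g(g-1)\psi-12\lambda+\delta_0-\sum_{j=1}^{g-1}4j(j-1)\,\delta_j
\end{align*}
on $\Mb_{g,1}$. Together with $\delta_0,\dots,\delta_{g-1}$ they form a basis. The class $\mu$ is pulled back from $\Mb_g$, and it is nef over $\M_{g,1}$ by \cite{M1}.

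To interpret $\vartheta$, let $\pi$ be the universal curve, $S$ its section, and $Y_j$ the divisor swept out by the unmarked sides of genus $j$. Put
$$\mathcal L=(2g-2)S-\omega_\pi-\sum_j(2j-1)Y_j .$$
Mumford's formula $\pi_*(\omega_\pi^2)=12\lambda-\sum_{j\ge0}\delta_j$ gives $\vartheta=-\pi_*(\mathcal L^2)$. Since $\mathcal L$ has degree zero on the fibres, $\vartheta$ is nef over $\M_{g,1}$ by the Hodge index theorem. Over the minimal stratum $\mathcal L$ is trivial on the fibres, so
\begin{equation}\label{tau}
\vartheta=4g(g-1)\psi-12\lambda=0\quad\text{on }\cP(2g-2).
\end{equation}
This is the relation expressed by the non-vanishing of the Bergman tau function on the stratum, cf. \cite{KZ}.

\begin{theorem}\label{cone}
Let $g\ge g_0$. The class
$$F=\alpha\mu+\beta\vartheta+\sum_{j=0}^{g-1}d_j\delta_j$$
is nef over $\M_{g,1}$ if and only if $\alpha,\beta,d_0,\dots,d_{g-1}$ are all non-negative.
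\end{theorem}

\begin{proof}
Sufficiency has just been recalled. Let $F$ be nef over $\M_{g,1}$. By \cite{BDPP}, its pullback to any irreducible normal projective variety whose image meets $\M_{g,1}$ is pseudo-effective.

On a smooth fibre of $\Mb_{g,1}\to\Mb_g$ the classes $\mu$ and $\delta_j$ have degree zero, and $\vartheta$ has positive degree. So $\beta\ge0$.

For the $d_j$ we use hyperelliptic curves, as Moriwaki does in the unpointed case. Those with a marked Weierstrass point are parametrized by $\Mb_{0,2g+2}/S_{2g+1}$. For $2\le m\le2g$, let $\Xi_m$ be the boundary divisor on which $m$ of the unordered points come together. The $\Xi_m$ form a basis of the rational Picard group and span the pseudo-effective cone \cite{R}.\footnote{Briefly, put $d=2g+1$. An effective divisor without boundary components is given by a symmetric translation-invariant form of degree $e_d$ in $d$ variables. Let $e_m$ be its order where $m$ variables coincide. The coefficient of $\Xi_m$ is a positive multiple of $\frac{e_d}{d(d-1)}-\frac{e_m}{m(m-1)}$. Intersecting the tangent cones with rational normal curves gives $(m-1)e_{m+1}\ge(m+1)e_m$, so this coefficient is non-negative.} For $j\ge1$ the class $\delta_j$ pulls back to a positive multiple of $\Xi_{2j+1}$. The class $\delta_0$ pulls back to a positive combination of the $\Xi_m$ with $m$ even.

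The classes $\mu$ and $\vartheta$ pull back to combinations of the $\Xi_m$ with $m\ge4$ even. For $\mu$ this is the Cornalba--Harris formula for the Hodge class \cite[Proposition 4.7]{CH}. For $\vartheta$, note that $\mathcal L$ is trivial on the smooth fibres. It also has degree zero on every component of the general fibres over $\Xi_2$ and $\Xi_{2j+1}$, so there it is rationally a pullback from the base. Thus the coefficients of $F$ at $\Xi_2$ and $\Xi_{2j+1}$ are positive multiples of $d_0$ and $d_j$, and all $d_j$ are non-negative.

Finally, let $T$ be as in Theorem \ref{notbig}. By \eqref{tau}, the pullback of $F$ to $\Tb$ is $(8g+4)\alpha\lambda$ plus a boundary divisor. Corollary \ref{neg} gives $\alpha\ge0$.
\end{proof}

\begin{corollary}
Let $g\ge g_0$, $\epsilon>0$ and $A>0$. There is a semistable fibration of genus $g$ with a section $S$ such that
$$\omega^2>\bigl(4g(g-1)-\epsilon\bigr)\,\omega\cdot S+A\,\delta,$$
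where $\omega$ is the relative canonical class and $\delta$ is the number of nodes in the fibres.
\end{corollary}

\begin{proof}
We may take $\epsilon$ and $A$ rational. The class $(4g(g-1)-\epsilon)\psi-12\lambda+(A+1)\sum\delta_j$ has $\alpha<0$, so it is not nef over $\M_{g,1}$.
\end{proof}

\subsection{Strata of meromorphic differentials}

\begin{theorem}\label{mero}
Let $g>g_0$, and let $m$ be a signature in genus $g$ with at least one negative entry. If $\cP(m)$ is non-empty, then its coarse space is not affine.
\end{theorem}

\begin{proof}
Let $T\subset\cP(2g-4)$ be the component given by Theorem \ref{notbig} in genus $g-1$. Consider differentials of genus one and signature $(m,2-2g)$ with zero residue at the last pole. In positive genus, every collection of residues that has sum zero and is non-zero at the simple poles is realized \cite{GT}. So such differentials exist unless the only pole of $m$ is a single simple one, and then $\cP(m)$ is empty. Let $Q$ be a component of their locus.

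Gluing the last pole to the marked point of a curve from $T$ gives a vertical prime divisor $D\subset\Pb(m)$. The complement $D^\circ$ in $D$ of the other boundary divisors is finite and surjective over $T\times Q$. On $D^\circ$, a positive multiple of the normal bundle has class $-\psi-\psi'$, where $\psi$ and $\psi'$ are the cotangent classes at the two branches of the node.

Suppose that $\cP(m)$ is affine. Then some regular function on it has a pole along $D$, since otherwise the valuation ${\rm ord}_D$ would have a centre in $\cP(m)$. The leading coefficient of this function is a non-zero section of a positive power of the normal bundle, regular on $D^\circ$. Restrict it to the fibre over a general point of $Q$ and take the norm to $T$. We get a non-zero section of a negative multiple of $\psi$ on $T$. By \eqref{tau} in genus $g-1$, it follows that $-\lambda$ plus a boundary divisor is effective on $\Tb$. This contradicts Corollary \ref{neg}.
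\end{proof}

Three comments are in order.

Theorem 1.2 of \cite{Ch2} asserts that every stratum of $k$-differentials with a pole of order at least $k$ is affine. The $k$-th powers of abelian differentials form closed subvarieties of such strata, so Theorem \ref{mero} gives counterexamples for every $k$. In \cite{Ch2} affineness is derived from the vanishing of tautological classes on the stratum. Such a vanishing makes an ample class equivalent to a boundary divisor, which proves quasi-affineness, but it does not make that divisor effective. The absence of complete curves in meromorphic strata \cite{Ch1} is not affected.

Theorem \ref{cone} says that the numerical class with $\vartheta=\delta_0=\dots=\delta_{g-1}=0$ and $\lambda>0$ lies in the closed cone generated by curves meeting $\M_{g,1}$. Whether some multiple of it is represented by a single such curve remains open.

The numbers $M_n$ decrease only like $1/\log n$, so the value of $g_0$ implicit in the proof is very large. We do not know for which small genera Theorem \ref{cone} holds.

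\end{document}
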